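\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{definition}[prop]{Definition}
\newtheorem{theorem}[prop]{Theorem}
\newenvironment{Proof}[1][Proof]{\par\medskip\noindent{\em #1.} }{\hfill$\square$\par\medbreak}
\newcommand{\R}{\mathbb R}

\title{Kolmogorov and Bernoulli properties of Poisson measures under the Rayleigh gas dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the equilibrium dynamics of a ball moving freely in an infinite ideal gas has the Kolmogorov property, and is in particular ergodic and mixing. This holds for every mass in dimension $d\geq 2$, and in dimension one when the ball is heavier than the atoms. For $d\geq 3$ the dynamics is Bernoulli. No confinement or scaling limit is involved. The proofs treat the dynamics as a random transformation of a Poisson measure, and rely on the vanishing of a finite difference gradient on the Pinsker algebra and on stopping sets.
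\end{abstract}

\section{Introduction}

The ergodic theory of Poisson measures under deterministic, intensity preserving transformations is classical. The ideal gas is a Kolmogorov system \cite{vs}, and a transformation that sends all points to infinity induces a Bernoulli shift, cf.\ Theorem~4.8 of \cite{roy}. Much less is known when the motion of a point depends on the configuration. Privault \cite{pinv} proved invariance of the Poisson measure under a cyclic condition on the finite difference gradient of the transformation, and obtained mixing in \cite{pmix} when such a condition holds for all iterates jointly. On the Wiener space, the ergodicity of the simplest adapted rotation, the L\'evy transformation, was settled only recently \cite{ling}.

The basic interacting example from mechanics is the Rayleigh gas. A ball of mass $M$, the {\em molecule}, moves in $\R^d$ and collides elastically with point particles of mass one, the {\em atoms}, which do not interact with each other. As seen from the molecule, the Poisson measure with Maxwellian velocities is invariant. This is the standard mechanical model of a Brownian particle, cf.\ \cite{dgl}, \cite{st87}. No cyclic condition is available here, since two atoms that hit the molecule in turn influence each other.

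The Bernoulli property is known for {\em confined} versions of the model. It was proved by Goldstein, Lebowitz and Ravishankar \cite{glr} for a molecule kept in an interval, by Boldrighini, Pellegrinotti, Presutti, Sinai and Soloveichik \cite{bppss} on a half line with a force pushing the molecule towards a wall, and by Erd\H{o}s and Tuyen \cite{et} in higher dimensions with a barrier that only atoms can cross. A free molecule can catch up with atoms it met arbitrarily long before. For the free molecule on the line, Sinai and Soloveichik \cite{ss} and Sz\'asz and T\'oth \cite{st86} bounded the variance of the displacement, see also \cite{btt}. To our knowledge, even the ergodicity of the free system has remained open in every dimension, apart from the case $d=M=1$, which reduces to the ideal gas by relabelling.

In this paper we prove that the free system has the Kolmogorov property when $d\geq2$, and when $d=1$ and $M>1$. For $d\geq 3$ we prove that it is Bernoulli. We do not obtain the Bernoulli property for $d\leq2$, the case $d=1$, $M<1$, or a central limit theorem for the displacement.

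The proof of the Kolmogorov property is a version of Hopf's argument, and requires no estimate on recollisions. The gradient of a function measurable for the Pinsker algebra vanishes at atoms that will never collide, and also at atoms that have never collided. Very fast atoms are of the second kind before a collision and of the first kind after it. They can therefore be used to steer the molecule and to expel the other atoms one at a time, without changing the function. The idea of clearing the system by prescribing the incoming atoms is taken from the confined models \cite{glr}, \cite{et}. For the Bernoulli property we glue an independent past and future together. The atoms met by a trajectory form a stopping set, like the convex hulls in Section~4 of \cite{pinv}, and for $d\geq3$ the past and future sets have an intersection of finite measure.

We proceed as follows. Section~\ref{s2} introduces the dynamics and the gradient. The main results, Theorems~\ref{tK} and \ref{tB}, are stated in Section~\ref{s3} and deduced there from two propositions. Section~\ref{s4} gives examples. The two propositions are proved in Sections~\ref{s5} and \ref{s6}. The appendix, Section~\ref{s7}, contains an estimate on lines and the construction of the dynamics.

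\section{Poisson measures, collisions and finite difference operators}
\label{s2}

Fix $d\geq1$ and $r,\varrho,M>0$. Let $\gamma$ be the standard Gaussian density on $\R^d$, and let $\gamma_M$ be the centered Gaussian law with covariance $I/M$. An atom is a point $z=(q,v)$ of $X=\R^d\times\R^d$, and $\pi_\sigma$ is the Poisson measure on $X$ with intensity
$$
\sigma(dz)=\varrho\,\gamma(v)\,dq\,dv .
$$
Configurations $\omega$ are viewed both as sets and as counting measures. Free motion during a time $t$, seen from a point $y\in\R^d$, is the map
$$
\theta_{t,y}(q,v)=(q+tv-y,v),
$$
which preserves $\sigma$ and $\pi_\sigma$. We will use the Mecke identity
\begin{equation}
\label{mecke}
E\Big[\sum_{z\in\omega}u(\omega,z)\Big]=E\Big[\int_X u(\omega\cup\{z\},z)\,\sigma(dz)\Big],\qquad u\geq 0,
\end{equation}
and its multivariate form, cf.\ Chapter~4 of \cite{lp}.

A {\em state} is a pair $\xi=(V,\omega)$, where $V\in\R^d$ is the velocity of the molecule and $\omega$ has no atom with $|q|\leq r$. The equilibrium measure $\mu$ is $\gamma_M\otimes\pi_\sigma$ conditioned on the set $\Xi$ of states. Functions on $\Xi$ are extended by zero.

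\begin{definition}
For $\xi=(V,\omega)\in\Xi$ and $z=(q,v)$ with $|q|>r$, we write $\xi+z=(V,\omega\cup\{z\})$ and
$$
D_zF(\xi)=F(\xi+z)-F(\xi).
$$
\end{definition}

Suppose that $(V,z_1,\ldots,z_k)$ has a Lebesgue density and that, given this vector, the law of $\omega$ is absolutely continuous with respect to $\pi_\sigma$. By \eqref{mecke}, whenever $(V,\omega)+z_1+\cdots+z_k$ is a state, it almost surely avoids any given $\mu$-null set. Likewise the pair $((V,\omega),z_1)$ avoids any given $\mu\otimes\sigma$-null set. We call such states and pairs {\em generic}.

The molecule is a ball of radius $r$ with center $Q(t)$, $Q(0)=0$. All particles move freely between collisions. A collision occurs when $q=Q+rn$ with $|n|=1$ and $a:=(V-v)\cdot n>0$, and it changes the velocities to
\begin{equation}
\label{coll}
V'=V-\frac{2a}{M+1}\,n,\qquad v'=v+\frac{2Ma}{M+1}\,n .
\end{equation}
Let $S_t\xi$ denote the state at time $t$, seen from $Q(t)$. For $R\geq r$, the {\em local state} $Y^R_t$ consists of the velocity $V_t$ and of the atoms of $S_t\xi$ with $|q|\leq R$. The next result is known, cf.\ \cite{dgl}, \cite{ss}, \cite{st87}, and its proof is recalled in the appendix.

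\begin{prop}
\label{exist}
For $\mu$-a.e.\ state the motion is defined for all $t\in\R$. In bounded time intervals there are finitely many collisions, each of which involves one atom and has $a>0$. The flow $(S_t)_{t\in\R}$ preserves $\mu$.
\end{prop}

We will prescribe collisions by means of the following coordinates. Let the molecule move with constant velocity $V$. An atom that hits it at time $s>0$ is determined by $s$, by the new velocity $V'\neq V$, and by the tangential part $w\in n^\perp$ of its own velocity. Indeed, \eqref{coll} gives
\begin{equation}
\label{coord}
\begin{gathered}
n=\frac{V-V'}{|V-V'|},\qquad a=\frac{M+1}{2}\,|V-V'|,\\
v=w+(V\cdot n-a)n,\qquad v'=w+(V'\cdot n+a)n .
\end{gathered}
\end{equation}
Since $dq\,dv=r^{d-1}a\,ds\,dn\,da\,dw$, the change of variables $z\leftrightarrow(s,V',w)$ preserves null sets in both directions. By convexity, the two particles have no other contact as long as they move freely. Note that $w$ has no effect on the molecule. We also recall that the motion of the molecule and of finitely many atoms, seen from the molecule, preserves Lebesgue measure.

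\begin{definition}
The $R$-tube of a path $\Gamma:I\to\R^d$ is
$$
K_R(\Gamma)=\{(q,v)\in X\ :\ |q+tv-\Gamma(t)|\leq R\mbox{ for some }t\in I\}.
$$
We denote by $K_R^-(\xi)$ and $K_R^+(\xi)$ the $R$-tubes of $(Q(t))_{t\leq0}$ and $(Q(t))_{t\geq0}$.
\end{definition}

Atoms outside $K_R^\pm(\xi)$ move freely for $\pm t\geq0$ and stay at distance more than $R$ from the molecule. This gives the {\em stopping property}: if $\omega'$ agrees with $\omega$ on $K^\pm_R(V,\omega)$, then $(V,\omega')$ and $(V,\omega)$ have the same $Q(t)$ and $Y_t^R$ for $\pm t\geq0$, hence the same set $K^\pm_R$. In particular,
\begin{equation}
\label{stop}
z\in K_R^\pm(\xi+z)\quad\Longleftrightarrow\quad z\in K_R^\pm(\xi).
\end{equation}

By Birkhoff's theorem, $Q(t)/t$ has finite limits as $t\to\pm\infty$. Therefore
$$
\Lambda(\xi):=\sup_{t\neq0}\frac{|Q(t)|}{|t|}<\infty,\qquad \mu\mbox{-a.s.}
$$
Projecting on a unit vector $e$, we see that fast atoms miss the trajectory:
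\begin{equation}
\label{fast}
q\cdot e>R\quad\mbox{and}\quad \pm v\cdot e\geq\Lambda(\xi)\qquad\Longrightarrow\qquad (q,v)\notin K_R^\pm(\xi).
\end{equation}

\section{Main results}
\label{s3}

Let $\Pi$ be the Pinsker $\sigma$-algebra of $S_1$, that is, its largest factor of entropy zero. We use the following facts, cf.\ \cite{rs} and Chapter~18 of \cite{glasner}.
\begin{itemize}
\item[(i)] $S_1$ is a Kolmogorov automorphism if and only if $\Pi$ is trivial.
\item[(ii)] For a finite partition $P$, the past and future tail $\sigma$-algebras of the process $(P\circ S_k)_{k\in\mathbb Z}$ coincide up to null sets. Denote them by $\mathcal T(P)$. If finite partitions $P_j$ increase to the full $\sigma$-algebra, then $\mathcal T(P_j)$ increases to $\Pi$.
\item[(iii)] $\Pi$ is invariant under every automorphism commuting with $S_1$, in particular under every $S_t$.
\end{itemize}
The next proposition is proved in Section~\ref{s5}.

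\begin{prop}
\label{pgrad}
Assume that $d\geq2$, or that $d=1$ and $M>1$. Let $F$ be bounded and $\Pi$-measurable. Then $F$ does not depend on $V$, and
$$
D_zF(\xi)=0
$$
for $\mu\otimes\sigma$-a.e.\ $(\xi,z)$ such that $z$ is closer to the molecule than every atom of $\xi$.
\end{prop}

\begin{theorem}
\label{tK}
Assume that $d\geq2$, or that $d=1$ and $M>1$. Then $S_t$ is a Kolmogorov automorphism of $(\Xi,\mu)$ for every $t\neq0$. In particular, the Rayleigh gas is ergodic and mixing of all orders.
\end{theorem}
\begin{Proof}
We take $t=1$, as the unit of time plays no role in any of the arguments. Let $F$ be bounded and $\Pi$-measurable, and let $\kappa$ be the map that deletes the atom closest to the molecule. By Proposition~\ref{pgrad} and \eqref{mecke} we have $F=F\circ\kappa$ a.s. By \eqref{mecke} again, the image of $\mu$ under $\kappa$ is absolutely continuous with respect to $\mu$. Hence $F=F\circ\kappa^k$ a.s.\ for all $k\geq 1$.

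Thus, for every $L$, the function $F$ is almost surely unchanged when all atoms with $|q|\leq L$ are deleted. Since $F$ does not depend on $V$, it is independent of $Y_0^L$ for every $L$. Therefore $F$ is constant.
\end{Proof}

For a stationary process $(Y_t)$, let $\beta(g)$ be the total variation distance, with values in $[0,1]$, between the law of $((Y_t)_{t\leq0},(Y_t)_{t\geq g})$ and the product of its two marginals. The process is {\em absolutely regular} if $\beta(g)\to0$ as $g\to\infty$. The next proposition is proved in Section~\ref{s6}.

\begin{prop}
\label{pglue}
Let $d\geq3$ and $R\geq r$. For some integer $g$, the law of
$$
\big((Y^R_t)_{t\leq0},(Y^R_t)_{t\geq g}\big)
$$
is not singular with respect to the product of its two marginals.
\end{prop}

\begin{theorem}
\label{tB}
Let $d\geq3$ and $M>0$. Then $(Y_t^R)_{t\in\R}$ is absolutely regular for every $R\geq r$, and $S_t$ is isomorphic to a Bernoulli shift for every $t\neq0$.
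\end{theorem}
\begin{Proof}
We use the dichotomy of Berbee and Bradley, cf.\ \cite{berbee} and Section~4 of \cite{bradley}. If a strictly stationary sequence is mixing in the ergodic theoretic sense, then either $\beta(g)\to0$, or $\beta(g)=1$ for all $g$. The sequence $Z_k=(Y^R_t)_{k\leq t<k+1}$ takes values in a standard Borel space and is mixing by Theorem~\ref{tK}. Proposition~\ref{pglue} excludes the second alternative, so $(Y^R_t)$ is absolutely regular.

Every finite partition measurable with respect to some $Y_0^R$ is therefore weak Bernoulli for $S_t$, and generates a Bernoulli factor by \cite{fo}. Such factors increase to the whole system, and an increasing union of Bernoulli factors is Bernoulli, cf.\ \cite{orn}.
\end{Proof}

\section{Examples}
\label{s4}

We assume the hypothesis of Theorem~\ref{tK}.

\medskip\noindent{\em 1. Return to equilibrium.}
Let the initial law have a density $\phi$ with respect to $\mu$. For instance, the velocity of the molecule may have any Lebesgue density, and the gas may have a different density and temperature in a bounded region. By mixing,
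$$
E_\mu\big[\phi\,{\bf 1}_A(Y_t^R)\big]\longrightarrow\mu(Y_0^R\in A),\qquad t\to\infty,
$$
for every measurable set $A$. In particular the law of $V_t$ converges to $\gamma_M$.

For $d\geq3$, absolute regularity makes the future tail of $Y^R$ trivial. Hence $E_\mu[\phi\mid Y^R_s,\ s\geq t]\to1$ in $L^1$, and the law of the whole process $(Y_{t+s}^R)_{s\geq0}$ converges to equilibrium in total variation.

\medskip\noindent{\em 2. Equipartition along a single trajectory.}
Almost surely, the empirical law of $(V_t)_{0\leq t\leq T}$ converges to $\gamma_M$ as $T\to\infty$, and
$$
\frac1T\int_0^T\frac M2|V_t|^2\,dt\longrightarrow\frac d2 .
$$

\medskip\noindent{\em 3. Convex hulls.}
Let $d=1$. An atom lies outside $K_r^+(\xi)$ exactly when its half line stays above the graph of $Q+r$ or below the graph of $Q-r$. Up to a null set, $K_r^+(\xi)$ is thus determined by the convex hull of the future trajectory in space-time. Lemma~\ref{lmarkov} below then says that the atoms missing this hull are conditionally Poisson. This is a dynamical counterpart of the convex hull example of \cite{pinv}.

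\section{Gradients on the Pinsker algebra}
\label{s5}

In this section we prove Proposition~\ref{pgrad}. Throughout, $F$ is bounded and $\Pi$-measurable.

\begin{lemma}
\label{lhopf}
We have $D_zF(\xi)=0$ for $\mu\otimes\sigma$-a.e.\ $(\xi,z)$ such that $z\notin K_r^+(\xi)$ or $z\notin K_r^-(\xi)$.
\end{lemma}
\begin{Proof}
First let $F$ be $\mathcal T(P)$-measurable, where $P$ is a finite partition depending only on $Y^R_0$. If $z=(q,v)\notin K_r^+(\xi)$, the molecule has the same future in $\xi$ and in $\xi+z$, and the added atom moves freely. For a.e.\ $z$, the velocity $v$ differs from $\lim_{t\to\infty}Q(t)/t$, so this atom is eventually at distance more than $R$ from the molecule. The two states then have the same $P$-name from some time $k$ on.

For every $k$, the function $F$ is a.e.\ equal to a function of the $P$-name from time $k$ on. Since $\xi$ and $\xi+z$ are generic, $F(\xi+z)=F(\xi)$. By (ii), $F$ is also measurable for the past tail, and the same argument applies when $z\notin K_r^-(\xi)$.

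A general $F$ is, by (ii), a $\mu$-a.e.\ limit of such functions. Their gradients converge $\mu\otimes\sigma$-a.e.\ to that of $F$.
\end{Proof}

\begin{lemma}
\label{lvel}
If $d\geq2$, or if $d=1$ and $M>1$, then $F(V,\omega)=F(V',\omega)$ for a.e.\ $(V,V',\omega)$.
\end{lemma}
\begin{Proof}
Fix $t>0$ and let $G=F\circ S_{-t}$, which is $\Pi$-measurable by (iii). Consider parameters $V,V'\in\R^d$ and $s\in(0,t)$. When $d=1$ we use a further parameter $h>0$, and when $d\geq2$ we set $h=0$. Put
$$
y=sV+(t-s)V'+h,\qquad b=t(|V|+|V'|)+h .
$$
Let $A$ be the event that no freely moving atom of $\omega$ comes within distance $r+b$ of the origin during $[0,t]$. All paths of the center used below stay within distance $b$ of the origin, so on $A$ the molecule does not meet $\omega$. We claim that, for a.e.\ choice of the parameters and a.e.\ $\omega\in A$,
\begin{equation}
\label{steer}
F(V,\omega)=G(V',\theta_{t,y}\omega).
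\end{equation}
Write $\xi=(V,\omega)$ and $\xi'=(V',\theta_{t,y}\omega)$.

\medskip\noindent{\em a) The case $d\geq2$.}
Let $z$ be the atom with coordinates $(s,V',w)$ in \eqref{coord}. On $A$ we have
$$
S_t(\xi+z)=\xi'+z',
$$
where $z'$ is this atom at time $t$, seen from $y$. The pairs $(\xi,z)$ and $(\xi',z')$ are generic, since the two-body motion preserves Lebesgue measure and $\theta_{t,y}$ preserves $\pi_\sigma$.

The states $\xi$ and $\xi'$ do not depend on $w$. As $|w|\to\infty$, the atom $z$ has position $-sw+O(1)$ and velocity $w+O(1)$, while $z'$ has position $(t-s)w+O(1)$ and velocity $w+O(1)$. By \eqref{fast} with $e=\mp w/|w|$, we get $z\notin K_r^-(\xi)$ and $z'\notin K_r^+(\xi')$ for all large $|w|$. For a.e.\ such $w$, Lemma~\ref{lhopf} gives
$$
F(\xi)=F(\xi+z)=G(\xi'+z')=G(\xi').
$$
The two outer terms do not involve $w$, and \eqref{steer} follows.

\medskip\noindent{\em b) The case $d=1$, $M>1$.}
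We use two atoms and a large parameter $U$. The atom $z_1$ hits the molecule from the left at time $s$ and changes its velocity from $V$ to $U$. The atom $z_2$ hits it from the right at time $s'=s+h/(U-V')<t$ and changes its velocity from $U$ to $V'$. The molecule is then at $y$ at time $t$. By \eqref{coord}, the velocities of the atoms before and after their collisions are
\begin{align*}
v_1&=\tfrac12\big((M+1)U-(M-1)V\big),& v_1'&=\tfrac12\big((M+1)V-(M-1)U\big),\\
v_2&=\tfrac12\big((M+1)V'-(M-1)U\big),& v_2'&=\tfrac12\big((M+1)U-(M-1)V'\big).
\end{align*}
Since $M>1$, we have $v_1,v_2'\to+\infty$ and $v_1',v_2\to-\infty$ as $U\to\infty$. For large $U$ there is thus no other collision in $[0,t]$, and
$$
S_t(\xi+z_1+z_2)=\xi'+z_1'+z_2' .
$$
Again $\xi$ and $\xi'$ do not depend on $U$. By \eqref{fast}, for large $U$ we have $z_1,z_2\notin K_r^-(\xi)$ and $z_1',z_2'\notin K_r^+(\xi')$.

The change of variables $(s,U,h,V')\leftrightarrow(z_1,z_2)$ preserves null sets, so all the states involved are generic. By the stopping property, adding one of the two atoms does not change the relevant tube. Applying Lemma~\ref{lhopf} twice at each end, we obtain \eqref{steer}.

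\medskip
To conclude, let $x=y-tV'=s(V-V')+h$. On $A$ we have $S_t(V',\theta_{0,x}\omega)=\xi'$, so that \eqref{steer} reads
$$
F(V,\omega)=F(V',\theta_{0,x}\omega).
$$
Let $t\to0$ along a sequence, and choose $(s,h)\to0$ outside the exceptional null sets. Then $x\to0$, and almost every $\omega$ without atoms in $\{|q|\leq r\}$ eventually belongs to $A$. Translations act continuously on $L^2(\pi_\sigma)$, so the right-hand side tends to $F(V',\omega)$ in probability.
\end{Proof}

\begin{Proof}[Proof of Proposition~\ref{pgrad}]
Let $t>0$ and $G=F\circ S_{-t}$. By Lemma~\ref{lvel} we may write $F$ and $G$ as functions of the configuration alone. Giving the molecule the velocity $y/t$, we find that for a.e.\ $(y,\omega)$,
\begin{equation}
\label{straight}
G(\theta_{t,y}\omega)=F(\omega),
\end{equation}
provided the molecule meets no atom of $\omega$ on its straight path from $0$ to $y$.

Fix $\eta>0$ and $z=(q,v)$ with $|q|>r$. Let $A$ be the event that $\omega$ has no atom within distance $|q|+3\eta$ of the origin. We send the molecule towards $z$, with a velocity $V$ such that $tV$ is uniform in a small ball centered at $(|q|-r+\eta)q/|q|$.

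After rescaling time by $t$, the atom is asymptotically at rest as $t\to0$. When $tV$ is the center of the ball, the limiting collision is head-on and does not increase the speed of the molecule. By continuity we can therefore fix the radius of the ball and $c>0$ so that, for all small $t$, the two-body motion has the following properties:
\begin{itemize}
\item[--] the collision occurs at a time $s<t$;
\item[--] the center of the molecule stays within distance $|q|-r+2\eta$ of the origin during $[0,t]$;
\item[--] the outgoing velocity of the atom satisfies $v'\cdot n\geq c/t$.
\end{itemize}
Let $y=sV+(t-s)V'$ be the final position of the molecule, and let $z'=(q',v')$ be the final state of the atom seen from $y$. We have $q'\cdot n>r$.

Let $V''$ be an independent variable with law $\gamma_M$. Let $B_t$ be the event that no atom of $\omega$ comes within distance $|q|+2\eta$ of the origin during $[0,t]$, and that
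$$
\Lambda(V'',\theta_{t,y}\omega)\leq c/t .
$$
Given $V$, the configuration $\theta_{t,y}\omega$ has law $\pi_\sigma$. Hence the probability that $(V'',\theta_{t,y}\omega)$ is a state violating this inequality is at most $\mu(\Lambda>c/t)$. It follows that $P(A\setminus B_t)\to0$ as $t\to0$.

On $B_t$, \eqref{fast} shows that $z'\notin K_r^+(V'',\theta_{t,y}\omega)$. Thus
$$
F(\omega\cup\{z\})=G(\theta_{t,y}\omega\cup\{z'\})=G(\theta_{t,y}\omega)=F(\omega).
$$
The first equality follows the motion. The second is Lemma~\ref{lhopf} at the state $(V'',\theta_{t,y}\omega)$, and the third is \eqref{straight}. These equalities hold outside a null set of $(z,V,V'',\omega)$. Indeed, the map $(V,z)\mapsto(V',z')$ preserves Lebesgue measure, and $y$ has a density when $(V,s,V',w)$ has one.

The two outer terms do not involve $t$, $V$ or $V''$. Letting $t\to0$ along a sequence, we get $D_zF=0$ a.s.\ on $A$ for a.e.\ $z$. It remains to let $\eta\to0$ along a sequence.
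\end{Proof}

\section{Stopping sets and absolute regularity}
\label{s6}

In this section we prove Proposition~\ref{pglue}. We fix $R\geq r$ and omit it from the notation. Constants $C$ depend only on $d,r,R,\varrho$ and $M$. The second part of the next lemma is the strong Markov property of Poisson measures at stopping sets, cf.\ \cite{zuyev}. We include the proof because our sets have infinite measure.

\begin{lemma}
\label{lmarkov}
Let $\xi=(V,\omega)$ have law $\mu$, and let $K$ be $K^-(\xi)$ or $K^+(\xi)$.
\begin{itemize}
\item[a)] If a random set $B\subset X$ is independent of $\omega$ given $V$, then
$$
E[\omega(K\cap B)]\leq E[\sigma(K\cap B)].
$$
This remains true when $\omega$ is conditioned to have no atom in a set of finite measure depending only on $V$.
\item[b)] Given $V$ and $\omega\cap K$, the configuration $\omega\setminus K$ is Poisson with intensity $\sigma$ restricted to $X\setminus K$. Equivalently, if $\omega'$ is independent of $\xi$ with law $\pi_\sigma$, then $(V,(\omega\cap K)\cup(\omega'\setminus K))$ has law $\mu$.
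\end{itemize}
\end{lemma}
\begin{Proof}
Part a) follows from \eqref{mecke} and \eqref{stop}. The two statements in b) are equivalent by the stopping property.

To prove them, fix $V$ and first replace $K$ by the tube $K_T$ of the corresponding trajectory of duration $T$. This set almost surely contains finitely many atoms. By the stopping property, $\omega\cap K_T$ is the only finite subset $\zeta$ of $\omega$ such that $\zeta\subset K_T(\zeta)$ and $\omega\setminus\zeta$ has no atom in $K_T(\zeta)$. Here $K_T(\zeta)$ is computed from the motion of the finite system. For $\varphi\geq0$, the multivariate Mecke identity gives
\begin{multline*}
E[\varphi(\omega\cap K_T,\omega\setminus K_T)]\\
=\sum_{k\geq0}\frac1{k!}\int{\bf 1}_{\{\zeta\subset K_T(\zeta)\}}\,e^{-\sigma(K_T(\zeta))}\,E\big[\varphi(\zeta,\omega'\setminus K_T(\zeta))\big]\,\sigma^{\otimes k}(d\zeta),
\end{multline*}
where $\sigma$ is restricted to $\{|q|>r\}$. This proves b) for $K_T$.

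As $T\to\infty$, the sets $K_T$ increase to $K$. On every bounded set, $(\omega\cap K_T)\cup(\omega'\setminus K_T)$ is therefore eventually equal to $(\omega\cap K)\cup(\omega'\setminus K)$, and b) follows.
\end{Proof}

The next lemma says that, with positive probability, the molecule could go straight on forever without meeting an atom from its past.

\begin{lemma}
\label{lescape}
Let $d\geq3$, and let $B$ be the tube of the ray $(tV)_{t\geq0}$. Then
$$
p:=\mu\big(\omega(K^-(\xi)\cap B)=0\big)>0 .
$$
By time reversal, the same holds for $K^+(\xi)$ and the ray $(tV)_{t\leq0}$.
\end{lemma}
\begin{Proof}
For an integer $T\geq1$, let $B_T$ and $B'_T$ be the tubes of the parts $t\leq T$ and $t\geq T$ of the ray. Let $\mu_T$ be $\mu$ conditioned on $\{|V|\leq1,\ \omega(B_T)=0\}$, with expectation $E_T$. By Lemma~\ref{llines} below, $\sigma(B_T)\leq CT$ when $|V|\leq1$, so $\mu_T\leq e^{CT}\mu$.

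Under $\mu$ every $V_t$ has law $\gamma_M$. Jensen's inequality then gives
$$
\exp\Big(\frac M4E_T|V_t|^2\Big)\leq e^{CT}E_\mu\big[e^{M|V_t|^2/4}\big],
$$
so that $E_T|V_t|\leq C\sqrt T$ for all $t\in\R$. By Lemmas~\ref{lmarkov}-a) and \ref{llines},
\begin{align*}
E_T[\omega(K^-\cap B)]&=E_T[\omega(K^-\cap B'_T)]\leq E_T[\sigma(K^-\cap B'_T)]\\
&\leq C\sum_{i\leq-1}\sum_{j\geq T}\frac{\sqrt T}{(j-i)^d}\leq CT^{5/2-d}.
\end{align*}
For large $T$ this is less than one. The event in the statement then has positive probability under $\mu_T$, hence under $\mu$.
\end{Proof}

\begin{Proof}[Proof of Proposition~\ref{pglue}]
Let $g$ be a large even integer. Let $\xi^1=(V^1,\omega^1)$ and $\xi^2=(V^2,\omega^2)$ be independent with law $\mu$. We construct a generic state which, with positive probability, has the past of $\xi^1$ before time $0$ and the future of $\xi^2$ after time $g$.

\medskip\noindent{\em Step 1. Construction.}
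Let $s$ be uniform on $[g/2,g/2+1]$, independently of $(\xi^1,\xi^2)$. Let $\Gamma$ be the path on $[0,g]$ that starts from $0$, with velocity $V^1$ until time $s$ and velocity $V^2$ afterwards. Put $y=\Gamma(g)$.

Let $z$ be the atom that causes this change of velocity, with coordinates $(s,V^2,w)$ in \eqref{coord}, where $w$ is conditionally standard Gaussian in $n^\perp$. Let $z'$ be its state at time $g$, seen from $y$. Set
$$
K^-=K^-(\xi^1),\qquad \tilde\omega=\theta_{g,y}^{-1}\omega^2,\qquad\tilde K=\theta_{g,y}^{-1}K^+(\xi^2).
$$
Thus $\tilde K$ is the tube of the future trajectory of $\xi^2$, started from $y$ at time $g$. We define
$$
\xi=\big(V^1,(\omega^1\cap K^-)\cup(\tilde\omega\setminus K^-)\big)+z .
$$

Given $(V^1,V^2,s,w)$, the configuration $\tilde\omega$ is independent of $\omega^1$, and its law is absolutely continuous with respect to $\pi_\sigma$. By Lemma~\ref{lmarkov}-b), the conditional law of $(\omega^1\cap K^-)\cup(\tilde\omega\setminus K^-)$ is also absolutely continuous. Since $(V^1,z)$ has a density, $\xi$ is generic.

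\medskip\noindent{\em Step 2. The gluing event.}
Let $\mathcal E$ be the event that
\begin{itemize}
\item[(a)] $\omega^1\cap K^-$ has no atom in $K(\Gamma)\cup\tilde K$;
\item[(b)] $\tilde\omega$ has no atom in $K(\Gamma)\cup(K^-\cap\tilde K)$;
\item[(c)] $z\notin K^-$ and $z'\notin K^+(\xi^2)$.
\end{itemize}
On $\mathcal E$, the configurations of $\xi$ and $\xi^1$ agree on $K^-$, so these states have the same local past. During $[0,g]$ the molecule meets only $z$, and it follows $\Gamma$. At time $g$ its velocity is $V^2$, and the configuration of $S_g\xi$ agrees with $\omega^2$ on $K^+(\xi^2)$. By the stopping property, on $\mathcal E$ we have
\begin{equation}
\label{glued}
Y_t(\xi)=Y_t(\xi^1),\quad t\leq0,\qquad\qquad Y_{g+t}(\xi)=Y_t(\xi^2),\quad t\geq0 .
\end{equation}

Let $\nu$ be the law, restricted to $\mathcal E$, of the pair of processes in \eqref{glued}. The right-hand sides show that $\nu$ is dominated by the product of the two marginals in the proposition. The left-hand sides, together with Step~1, show that $\nu$ is absolutely continuous with respect to the joint law. It remains to prove that $P(\mathcal E)>0$.

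\medskip\noindent{\em Step 3. Positivity.}
By Lemma~\ref{lescape} and independence, with probability at least $p^2$ we have both
\begin{equation}
\label{near}
\omega^1\big(K^-\cap K(\Gamma|_{[0,s]})\big)=0,\qquad
\tilde\omega\big(\tilde K\cap K(\Gamma|_{[s,g]})\big)=0 .
\end{equation}
Next consider
$$
N_1=\omega^1\big(K^-\cap(K(\Gamma|_{[s,g]})\cup\tilde K)\big),\qquad
N_2=\tilde\omega\big(\tilde K\cap(K(\Gamma|_{[0,s]})\cup K^-)\big).
$$
The set $K(\Gamma|_{[s,g]})\cup\tilde K$ does not depend on $\omega^1$, and it is the tube of a path defined for $t\geq s\geq g/2$. The lengths of this path over unit time intervals have bounded means and are independent of $\xi^1$. Lemmas~\ref{lmarkov}-a) and \ref{llines} give
$$
E[N_1]\leq C\sum_{i\leq-1}\sum_{j\geq g/2}\frac1{(j-i)^d}\leq Cg^{2-d}.
$$
The same bound holds for $N_2$, with the roles of $\xi^1$ and $\xi^2$ exchanged. Since $d\geq3$, we can fix $g$ so that the event $\mathcal E_0$ on which \eqref{near} holds and $N_1=N_2=0$ has positive probability.

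On $\mathcal E_0$, condition (a) holds, and no atom of $\tilde\omega\cap\tilde K$ violates (b). The event $\mathcal E_0$ is determined by $\xi^1$, $s$, $V^2$ and $\omega^2\cap K^+(\xi^2)$. Given these, Lemma~\ref{lmarkov}-b) shows that $\tilde\omega$ has no atom in $K(\Gamma)\setminus\tilde K$ with probability at least $e^{-\sigma(K(\Gamma))}>0$. Hence (a) and (b) hold together with positive probability.

Finally, given $\xi^1$, $\xi^2$ and $s$, condition (c) holds for all large $|w|$ by \eqref{fast}, as in the proof of Lemma~\ref{lvel}. Therefore $P(\mathcal E)>0$.
\end{Proof}

\section{Appendix}
\label{s7}

We first estimate the measure of the lines that meet two pieces of trajectory. The convergence of the double series in Section~\ref{s6} is what requires $d\geq3$.

\begin{lemma}
\label{llines}
Let $i<j$ be integers. Let $\Gamma$ and $\Gamma'$ be paths of lengths $\ell$ and $\ell'$, defined on subintervals of $[i,i+1]$ and $[j,j+1]$. Then
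$$
\sigma(K_R(\Gamma))\leq C(1+\ell),\qquad
\sigma\big(K_R(\Gamma)\cap K_R(\Gamma')\big)\leq C\,\frac{(1+\ell)(1+\ell')}{(j-i)^d}.
$$
\end{lemma}
\begin{Proof}
The two paths can be covered by at most $1+\ell$ and $1+\ell'$ balls of radius one. It thus suffices to treat paths contained in such balls, with centers $x$ and $x'$. Consider atoms with $k-1\leq|v|<k$, where $k\geq 1$. Membership in the first tube implies $|q+iv-x|\leq R+1+k$, and membership in the second implies $|q+jv-x'|\leq R+1+k$.

Integrating in $q$ gives the first bound. For the second, the map $(q,v)\mapsto(q+iv,q+jv)$ has Jacobian $(j-i)^d$, so the measure is at most
$$
\frac C{(j-i)^d}\sum_{k\geq1}(R+1+k)^{2d}e^{-(k-1)^2/2}.
$$
\end{Proof}

\begin{Proof}[Proof of Proposition~\ref{exist}]
Restrict the configuration to the cube $[-L,L]^d$, and regard the cube as a torus. The resulting system is a billiard with finitely many particles, for which the statement is classical, cf.\ Chapter~6 of \cite{cfs}.

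Fix $T$ and $R$. By stationarity, the mean of $\int_{-T}^T|V_t|\,dt$ in the periodic system is bounded in $L$. Collisions occur at the mean rate $\varrho r^{d-1}a\,\gamma(v)\,dv\,dn\,\gamma_M(dV)$. Hence the mean number of collisions in $[-T,T]$ in which the atom has speed larger than $\sqrt L$, before or after the collision, tends to zero as $L\to\infty$. So does the probability that some atom of the cube has initial speed larger than $\sqrt L$, and the probability that some atom outside the cube comes within distance $L/2$ of the origin by free motion during $[-T,T]$.

Consequently, with probability tending to one, no particle of the periodic system moves by more than $(T+1)\sqrt L$ during $[-T,T]$, and no atom that crosses the boundary of the cube comes within distance $R$ of the molecule. On this event, the periodic motion near the molecule is also the motion of the infinite system. This proves existence on $[-T,T]$. It also shows that $Y_t^R$ has the law of $Y_0^R$ for all $R$ and $|t|\leq T$, which is the invariance of $\mu$.
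\end{Proof}

\end{document}
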